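\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\g}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\pr}{\mathrm{pr}}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{theo-intro}{Theorem}
\newtheorem{cor-intro}[theo-intro]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[prop]{Definition}
\newtheorem*{defin*}{Definition}

\title[Compact Lorentz manifolds with large conformal group]{On the conformal group and the local symmetries of compact Lorentzian manifolds}
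\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth compact Lorentzian manifold of dimension at least four whose conformal group is non compact has non trivial local conformal vector fields on a dense open set. No analyticity and no invariant measure are assumed, and the group may be discrete. Consequently, a finite jet of the metric at a single point can force the whole conformal group to be finite.
\end{abstract}

\maketitle

\section{Introduction}

\subsubsection*{Two examples}
Write the Minkowski metric of $\R^n$ as $2\,du\,dv+|dx|^2$. The quotient of $\R^n\setminus\{0\}$ by a homothety is a compact conformal Lorentz manifold, the Hopf manifold. The boosts $(u,x,v)\mapsto(e^tu,x,e^{-t}v)$ act on it conformally. Almost every orbit tends to the image of the $u$-axis, with Jacobian tending to zero. So almost every point wanders, and Poincar\'e recurrence gives no information.

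On a wandering set one can try to destroy all local symmetry, by perturbing the metric on a small piece and transporting the perturbation by the group. In Riemannian signature this fails, because a map which shrinks volume increases the Weyl curvature. In Lorentz signature it need not increase it. The map $(u,x,v)\mapsto(e^{-a}u,e^{-b}x,e^{a-2b}v)$ multiplies volume by $e^{-nb}$, and it carries the conformal class of the wave
\[2\,du\,dv+|dx|^2+H(u,x)\,du^2\]
to that of the wave with profile $e^{2a-2b}H(e^au,e^bx)$. Let $H$ be a bump function, and let $b\to+\infty$ and $a/b\to-\infty$. Then volume collapses, while the new profile tends to zero with all its derivatives. Thus, for smooth metrics, the boundedness of curvature leaves room for arbitrary functions in a collapsing region.

\subsubsection*{Large groups and local symmetry}
The program of Gromov and D'Ambra \cite{Gr,DG} asks for a description of the compact manifolds with a rigid geometric structure whose automorphism group is non compact. Its first step is to show that such a structure has local Killing fields on a dense open set. This is known when the structure is real analytic, and when the group preserves a volume form. It underlies D'Ambra's theorem \cite{DA} that a compact simply connected analytic Lorentz manifold has a compact isometry group, and the work of Frances on smooth Lorentz isometries \cite{FrCoarse}. The step matters most when the group is large only through its discrete part. Piccione and Zeghib \cite{PZ} describe the Lorentz manifolds whose isometry group has infinitely many components, assuming that a somewhere timelike Killing field is given. When no field is given, one has first to produce one.

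A smooth conformal structure satisfies neither of the two hypotheses. In Riemannian signature the conclusion holds by the theorem of Ferrand and Obata \cite{Fe,Ob}: only the round sphere has a non compact conformal group. In Lorentz signature there are many compact manifolds whose conformal group is \emph{essential}, i.e., preserves no metric in the conformal class \cite{FrKlein}. The Lorentzian Lichnerowicz conjecture predicts that they are all conformally flat. The analogous statement is false in higher signature \cite{FrPseudo}.

For analytic metrics, the conjecture has been proved when the fundamental group is finite \cite{MP}, for the identity component in dimension three \cite{FM}, and in a local form for vector fields \cite{DFMPZ}. Other results assume local homogeneity \cite{Meh,LMZ}, or an action of a connected group such as $\mathrm{SL}(2,\R)$ \cite{PeSL}. In each of these settings, local conformal fields are available from the start. Our aim is to produce them for arbitrary smooth metrics and arbitrary non compact groups.

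\subsubsection*{Results}
Throughout, $(M,\mathbf g)$ is a compact connected $C^\infty$ Lorentzian manifold without boundary, of dimension $n\ge4$. Its conformal group is $\Conf(M,\mathbf g)$ and its Weyl tensor is $W$.

\begin{theo-intro}\label{thm:main}
If $\Conf(M,\mathbf g)$ is non compact, then every point of a dense open subset of $M$ has a connected neighborhood carrying a non zero conformal vector field.
\end{theo-intro}

This will follow from a more precise statement, which needs two notions. A non zero Weyl tensor is \emph{of type III or N} if it is contracted to zero by a one-parameter group of boosts. It then determines a lightlike direction $\ell$. The second notion is dynamical.

\begin{defin*}
A point $x\in M$ is \emph{collapsing} if the infimum $\rho(x)$ of the Jacobians $\Jac_\psi(x)$, $\psi\in\Conf(M,\mathbf g)$, is zero. Jacobians are taken with respect to the volume of $\mathbf g$.
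\end{defin*}

The measure $\mu=\rho\cdot\mathrm{vol}$ is finite and invariant under $\Conf(M,\mathbf g)$. It may be zero, as it is on the Hopf manifold.

\begin{theo-intro}\label{thm:structure}
Assume that $\Conf(M,\mathbf g)$ is non compact. Then every point of a dense open subset of $M$ has a connected neighborhood $O$ of one of the following kinds.
\begin{itemize}
\item[(a)] $O$ is conformally flat.
\item[(b)] The measure $\mu$ has positive density on $O$. Each point of $O$ is a zero of a local conformal field whose flow has unbounded $2$-jet at that point.
\item[(c)] Collapsing points are dense in $O$. The Weyl tensor is of type III or N on $O$, the distribution $\ell^\perp$ is smooth and integrable, and $O$ carries a non zero conformal field.
\end{itemize}
\end{theo-intro}

Case (b) comes from Gromov's recurrence argument. The work lies in the last assertion of (c).

Theorem~\ref{thm:main} lets one read a global property of the group at one point. Let $J$ be the finite jet of the Cartan curvature defined in Subsection~\ref{sub:jets}. The rank of $J$ over a point depends only on a finite jet of $\mathbf g$ at that point.

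\begin{cor-intro}\label{cor:finite}
Assume that $J$ is an immersion over one point of $M$ or, more generally, that there are no non zero germs of conformal fields at the points of some non empty open set. Then $\Conf(M,\mathbf g)$ is finite.
\end{cor-intro}

Nothing is assumed on the rest of the manifold, which may for instance contain conformally flat regions. In particular, no equivariant perturbation of an essential structure can remove the local symmetry from an open set, however small.

These results do not settle the Lichnerowicz conjecture. The conjecture predicts that (c) never occurs, and we do not prove this. We also do not construct a smooth invariant metric from the regions of kind (b).

\smallskip
Here is an outline of the proof. Section~\ref{sec:recurrence} treats the points which are not collapsing. In Section~\ref{sec:collapse} we show that a curved collapsing region is foliated by lightlike geodesics, along which all curvature jets are polynomial. These geodesics fill lightlike hypersurfaces, the \emph{fronts}. Here we use Zeghib's approximate stability \cite{Ze} and the holonomy sequences of Frances \cite{FrDeg}. The alternative between invariant volume and collapse, and the use of $W$ to produce lightlike hypersurfaces, appear in the analytic setting in Melnick and Pecastaing \cite{MP}.

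After that point the group plays no role, and we use twice that $M$ has finite volume. Suppose that there are no local conformal fields. By Section~\ref{sec:orbits}, a submanifold along which the jets are polynomial cannot come back close to itself. So the geodesics do not recur, and the cross section of a beam of geodesics must shrink. In Section~\ref{sec:geodesics} we deduce that the jets are polynomial on a larger and larger part of each front. These parts then cannot recur either. But in Section~\ref{sec:fronts} we show that they sweep out an infinite volume, because the boundedness of curvature keeps neighboring fronts apart.

\section{Preliminaries}

We fix an auxiliary Riemannian metric on $M$ to measure lengths. We write $\alpha\lesssim\beta$ if $\alpha/\beta$ is bounded above, and $\alpha\asymp\beta$ if moreover $\beta\lesssim\alpha$.

\subsection{The flat model}
Write $\R^{2,n}=\R e_1\oplus\R e_2\oplus\R^{n-2}\oplus\R e_2^*\oplus\R e_1^*$, where the pairs $(e_i,e_i^*)$ are hyperbolic. The group $G=\mathrm{PO}(2,n)$ acts on the Einstein universe, which is the space of isotropic lines. Let $P$ be the stabilizer of $o=[e_1]$. Let $A$ be the group of matrices
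\[d(a,b)=\mathrm{diag}\big(e^b,e^{b-a},\mathrm{Id},e^{a-b},e^{-b}\big),\]
and let $C$ be the compact factor of its centralizer. A vector in a representation has \emph{weight} $(i,j)$ if $d(a,b)$ multiplies it by $e^{ia+jb}$. We call $i$ its \emph{level} and $i+j$ its \emph{degree}. The weight spaces of $\g=\mathfrak{so}(2,n)$ are:
\[
\begin{array}{l|ccc}
&\text{level }-1&\text{level }0&\text{level }1\\ \hline
\text{degree }-1&\g_{-1,0}=\R T&\g_{0,-1}=E&\g_{1,-2}=\R L\\
\text{degree }0&\g_{-1,1}&\g_{0,0}&\g_{1,-1}\\
\text{degree }1&\g_{-1,2}=\R Z&\g_{0,1}=E^*&\g_{1,0}
\end{array}
\]
The last two rows form $\fp$. The first row is Minkowski space, with $T=\partial_u$, $L=\partial_v$ and $E\cong\R^{n-2}$, and $d(a,b)$ acts on it as in the Introduction.

The last two columns form the Lie algebra $\fr$ of the stabilizer $R$ of $[e_2^*]$. The last column is an abelian ideal $\fu$ of $\fr$, and we put $U=\exp\fu$. Note that $\fp+\fr$ has codimension one in $\g$. Every element of $Q=P\cap R$ can be written uniquely as
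\begin{equation}\label{eq:q}
q=m\,d(a,b)\exp(\zeta)\exp(\pi),\qquad m\in C,\quad\zeta\in\fu\cap\fp,\quad\pi\in E^*.
\end{equation}
Let $Q_0\subset Q$ be the subgroup where $\pi=0$. Let $S=\exp(E)\,CAU$, with Lie algebra $\fs$, so that $S\cap P=Q_0$.

The orbit $R\cdot o$ is the light cone of $[e_2^*]$ without its vertex. It is the union of the lightlike hyperplane $\exp(E+\R L)\cdot o$ and of one further generator. The group $R/U$ acts by M\"obius maps on the sphere $\Sph=E\cup\{\infty\}$ of generators. There $\exp E$ acts by translations, $d(a,b)$ acts by the factor $e^{-b}$, and $\exp E^*$ acts by the conjugates of translations under the inversion.

\subsection{Rolling}\label{sub:rolling}
Let $\pr:B\to M$ be the principal $P$-bundle of the conformal structure, and let $\omega$ be its normal Cartan connection \cite{CS}. The points of $B$ will be called \emph{frames}. Conformal maps lift to $B$ and preserve $\omega$. Each orbit map $\Conf(M,\mathbf g)\to B$ is a closed embedding \cite{Ko}. For $\xi\in\g$ we put $\hat\xi=\omega^{-1}(\xi)$.

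Let $c$ be a path in $G$ starting at $1$, and let $z\in B$. We denote by $z\star c$ the endpoint of the path $\hat c$ which starts at $z$ and satisfies $\hat c^*\omega=c^{-1}dc$, if this path exists. The domain of this operation is open, and the operation is continuous. We write $z\star\xi$ when $c(t)=\exp(t\xi)$, $0\le t\le1$. For $\psi$ conformal and $p\in P$,
\[\psi(z\star c)=\psi(z)\star c,\qquad (zp^{-1})\star(pcp^{-1})=(z\star c)\,p^{-1}.\]
Multiplying $c$ on the right by a path $p(t)$ in $P$ with $p(0)=1$ multiplies $z\star c$ by $p(1)$. Local existence for ordinary differential equations therefore gives the following.

\smallskip
\noindent\textbf{Short path criterion.} \textsl{Let $z$ range over a compact subset of $B$. If the path $c\cdot o$ is short enough, write $c=\exp(\xi)p$, with $\xi(t)$ of degree $-1$ and $p(t)\in P$. Then $z\star c$ is defined, and the distance from $z$ to $(z\star c)\,p(1)^{-1}$ is at most a constant times the length of $c\cdot o$.}
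\smallskip

Recall also that the lightlike geodesics of $M$ are the curves which develop into lightlike geodesics of the Einstein universe.

\subsection{Curvature jets}\label{sub:jets}
The curvature $\kappa:B\to\mathrm{Hom}(\Lambda^2\g,\g)$ is defined by
\[\omega\big([\hat\xi,\hat\eta]\big)=[\xi,\eta]-\kappa(\xi,\eta).\]
It vanishes when an argument is in $\fp$. Its components have degree $2$ or $3$, and those of degree $2$ form the Weyl tensor. The weights of $W$ are $(i,2-i)$, with $|i|\le2$.

Let $\cJ$ be the span of the functions $\hat\xi_1\cdots\hat\xi_k\varphi$, where $k\ge0$ and $\varphi$ is a component of $\kappa$. We call its elements \emph{jets}. They are invariant under $\Conf(M,\mathbf g)$, and each of them lies in a finite dimensional $P$-module. A jet $\varphi$ has weight $(i,j)$ if
\[\varphi\big(z\,d(a,b)^{-1}\big)=e^{ia+jb}\varphi(z).\]
If $\xi$ has weight $(i',j')$, then $\hat\xi\varphi$ has weight $(i-i',j-j')$. Moreover,
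\begin{equation}\label{eq:degree}
\text{every non zero jet of weight $(i,j)$ satisfies } i+j\ge2.
\end{equation}
Indeed, $[\hat\xi,\hat\eta]=\widehat{[\xi,\eta]}$ for $\xi\in\fp$. So the vertical fields can be moved to the right, where they act linearly on $\kappa$, and each remaining derivative raises the degree.

Let $J$ be the map formed by $\kappa$ and its derivatives up to order $\dim\g+1$. It takes values in a finite dimensional algebraic $P$-module, and $J(zp^{-1})=p\,J(z)$. Let $M^{\mathrm{reg}}$ be the dense open set over which the rank of $J$ is locally constant. Lifts of conformal fields annihilate $J$. The converse is the Frobenius theorem of Gromov \cite{Gr}, in the form for Cartan geometries given in \cite{Me,PeFrob} and \cite[Theorem~2.2]{FrVar}.

\begin{theo}\label{thm:frobenius}
If $\pr(z)\in M^{\mathrm{reg}}$, every vector in the kernel of $d_zJ$ is the value at $z$ of the lift of a conformal field defined near $\pr(z)$.
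\end{theo}

We will use that the orbits of a linear real algebraic group, or of a finite index subgroup, are embedded submanifolds \cite[\S3.1]{Zi}. We also use the elementary properties of semialgebraic sets \cite{BCR}.

\subsection{Polynomial densities on the sphere}
Let $C$ act orthogonally on a Euclidean space, and let $i+j>0$. A \emph{density} of weight $(i,j)$ is a function $f$ with values in this space, defined on an open subset of $R/U$, such that
\[f(hq^{-1})=e^{ia+jb}\,m\cdot f(h)\]
for $q$ as in \eqref{eq:q}. We identify it with the function $x\mapsto f(\exp x)$ on $E$.

The group $Q$ acts by left translation on germs of densities at $0$, and on their Taylor series. Write $\pi\cdot f$ for the action of $\exp\pi$, and $f_k$ for the homogeneous part of $f$ of order $k$. The group generated by $E$ and $E^*$ fixes the vector $e_2^*$, so its elements in $Q$ have $a=b$. Hence
\begin{equation}\label{eq:density}
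|(\pi\cdot f)(x)|=|\theta'(x)|^{\,i+j}\,|f(\theta(x))|,
\end{equation}
where $\theta$ is the M\"obius map $\exp(-\pi)$. The infinitesimal action $D_\pi$ is linear in $\pi$ and raises the order by one.

\begin{lem}\label{lem:sphere}
Let $k\ge1$.
\begin{enumerate}
\item If $f\ne0$ is a polynomial and $\pi\neq0$, then $\pi\cdot f$ is not a polynomial.
\item If $f\ne0$ is a polynomial with top part $f_N$, then $|\pi|^k\lesssim|(\pi\cdot f)_{N+k}|$ for small $\pi$.
\item If $f$ is a formal series with $f_0\ne0$, then $|(\pi\cdot f)_k|\to\infty$ as $\pi\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the function $\pi\cdot f$ is analytic away from the pole of $\theta$. By \eqref{eq:density} it is unbounded near the pole, so it is not a polynomial.

It follows that $D_\pi^kF\ne0$ for every non zero homogeneous polynomial $F$ and every $\pi\ne0$. By compactness of the unit sphere, $|D_\pi^kF|\asymp|\pi|^k$. The leading term in (2) is $D_\pi^kf_N/k!$, and the leading term in (3) is $D_\pi^kf_0/k!$.
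\end{proof}

\section{When the volume does not collapse}\label{sec:recurrence}

The function $\rho$ is upper semicontinuous, with values in $[0,1]$. The chain rule gives $\rho(\psi x)\Jac_\psi(x)=\rho(x)$, which is the invariance of $\mu$. The next argument is the classical one of \cite{Gr,DG}.

\begin{prop}\label{prop:recurrence}
Assume that $\Conf(M,\mathbf g)$ is non compact, and let $O$ be an open set without collapsing points. Then, for every frame $z$ over $O$, the stabilizer of $J(z)$ in $P$ contains an unbounded one-parameter subgroup.
\end{prop}

\begin{proof}
By Poincar\'e recurrence for $\mu$, almost every $x\in O$ admits a sequence $\psi_k\to\infty$ with $\psi_k(x)\to x$. For $z$ over such a point, write $\psi_k(z)=z_kp_k$ with $z_k\to z$. Then $p_k\to\infty$ in $P$, and $p_kJ(z)=J(z_k)\to J(z)$. The orbit of $J(z)$ is embedded, so $p_k$ is the product of a bounded sequence and a sequence in the stabilizer. Thus the stabilizer is non compact.

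An algebraic subgroup of $P$ is non compact exactly when its Lie algebra contains a non zero element with only real eigenvalues. Such an element generates an unbounded subgroup. This condition is closed in $z$, so it holds over all of $O$.
\end{proof}

\section{When the volume collapses}\label{sec:collapse}

\subsection{Adapted frames}
\begin{defin}
A frame $z$ is \emph{adapted} if all jets of level $\le0$ vanish at $z\star c$, for every path $c$ in $R$ such that $z\star c$ is defined.
\end{defin}

The set of adapted frames is closed. It is invariant under $Q$ and under rolling along paths in $R$. At an adapted frame, $W$ is zero or of type III or N, with $\ell$ spanned by $L$. Counting levels also gives
\[\kappa(\g,\fr)\subset\fr,\qquad\kappa(\fr,\fr)\subset\fu.\]

Consider a smooth family $z(u,t)$ of adapted frames with $\omega(\partial_t)\in\fr$. The structure equation and the first inclusion give
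\begin{equation}\label{eq:variation}
\partial_t\,\omega(\partial_u)\equiv-[\omega(\partial_t),\omega(\partial_u)]\pmod\fr.
\end{equation}
In particular, if $\omega(\partial_u)\in\fr$ for $t=0$, then this holds for all $t$. So, for $z$ adapted, the frames $z\star\xi$ with $\xi\in\fr$ small form an integral manifold of $\omega^{-1}(\fr)$. Its projection is a lightlike hypersurface, the local \emph{front} of $z$.

By the second inclusion, on any family of adapted frames tangent to $\omega^{-1}(\fr)$, the form $\omega$ modulo $\fu$ satisfies the Maurer--Cartan equation. If the parameter space is simply connected, the family thus has a \emph{development} in $R/U$, which we extend $Q$-equivariantly. The frames which develop into $S/U$ are tangent to $\omega^{-1}(\fs)$.

\begin{prop}\label{prop:existence}
Let $x$ be a collapsing point with $W(x)\neq0$. Then there are adapted frames over points arbitrarily close to $x$.
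\end{prop}

\begin{proof}
Choose conformal maps $\psi_k$ with $\Jac_{\psi_k}(x)\to0$. We pass to subsequences freely. We will first find bounded frames $z_k$, over points as close to $x$ as we wish, such that
\begin{equation}\label{eq:diagonal}
\psi_k(z_k)\,d(a_k,b_k)^{-1}\ \text{is bounded},\qquad a_k\le0,\quad b_k\to+\infty.
\end{equation}

Start with a fixed frame $z_k$ over $x$, and choose $p_k\in P$ such that $\psi_k(z_k)p_k^{-1}$ is bounded. The Jacobian is comparable to $|p_ke_1|^{-n}$, so $|p_ke_1|\to\infty$. The Cartan decomposition of $G$ gives
\[p_k=l_k\delta_kl_k',\qquad\delta_k=\mathrm{diag}\big(e^{\alpha_k},e^{\beta_k},\mathrm{Id},e^{-\beta_k},e^{-\alpha_k}\big),\quad\alpha_k\ge\beta_k\ge0,\]
with $l_k,l_k'$ bounded. Put $X=l_k'e_1$. This is an isotropic vector, and $|\delta_kX|\to\infty$. Two operations change the line $[X]$ while keeping $\delta_k$ and all the boundedness conditions.

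\begin{itemize}
\item[(i)] If $h_k$ and $\delta_kh_k\delta_k^{-1}$ are bounded in $G$, we may replace $X$ by $h_kX$. This only changes $l_k$ and $l_k'$.
\item[(ii)] Let $X(t)$ be a path of isotropic vectors starting at $X$, such that $[X(t)]$ is short enough and the length of $[\delta_kX(t)]$ tends to zero. Then we may replace $X$ by $X(1)$, moving $z_k$ by a small amount.
\end{itemize}
To see (ii), write $[l_k'^{-1}X(t)]=c_k(t)\cdot o$, where $c_k=\exp\xi_k$ and $\xi_k$ has degree $-1$. Write $p_kc_kp_k^{-1}=\exp(\eta_k)\tilde p_k$ as in the short path criterion, so that $\eta_k\to0$. By that criterion we may replace $z_k$ by $z_k\star c_k$, and $p_k$ by
\[\tilde p_k(1)\,p_k=\exp(-\eta_k(1))\,p_k\,c_k(1).\]

Let $X_+$ be the component of $X$ in $\R e_1\oplus\R e_2$. Then $|\delta_kX_+|\to\infty$. Put $\nu=X_+/|X_+|$, and let $\nu^*$ be the corresponding unit vector of $\R e_1^*\oplus\R e_2^*$. The component of $X$ in $\R\nu\oplus\R^{n-2}\oplus\R\nu^*$ is isotropic, so it has the form
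\[\lambda\big((1+\cos\vartheta)\,\nu+\sqrt2\sin\vartheta\;e-(1-\cos\vartheta)\,\nu^*\big),\]
with $\lambda>0$, $0\le\vartheta<\pi$ and $|e|=1$. Fix a small $\varepsilon>0$. Increase $\lambda$ by $\varepsilon$, then decrease $\vartheta$ by $\min(\varepsilon,\vartheta)$, and leave the remaining component of $X$ unchanged. This path has length $O(\varepsilon)$. Along it, $\delta_kX_+$ keeps its direction and its norm increases, while the other components of $\delta_kX$ have bounded size and bounded variation. So (ii) applies, and we may assume that $|X_+|$ is bounded below.

There is now a bounded element of the unipotent radical of the stabilizer of $\R e_1^*\oplus\R e_2^*$ which takes $X$ to $X_+$. Conjugation by $\delta_k$ does not expand this radical. By (i), we may assume that $X=X_1e_1+X_2e_2$. We still have $|\delta_kX|\to\infty$. There are three cases.

If $\alpha_k-\beta_k$ is bounded, we may replace $\delta_k$ by $d(0,\alpha_k)$. A rotation commuting with this element takes $[X]$ to $[e_1]$.

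If $\alpha_k-\beta_k\to\infty$ and $e^{\alpha_k-\beta_k}X_1$ is bounded, apply (i) to the transvection $e_2\mapsto e_2-(X_1/X_2)e_1$. We get $[X]=[e_2]$, and $\beta_k\to\infty$. Exchanging $e_1$ and $e_2$ turns $\delta_k$ into $d(\beta_k-\alpha_k,\beta_k)$ and $[X]$ into $[e_1]$.

If $\alpha_k-\beta_k\to\infty$ and $e^{\alpha_k-\beta_k}|X_1|\to\infty$, use (ii) to increase $|X_1|$ by a small fixed amount. Then (i) takes $[X]$ to $[e_1]$. Here $\delta_k=d(\alpha_k-\beta_k,\alpha_k)$.

In each case $l_k'$ now fixes $o$, and so does $l_k$. We can therefore absorb them into the frames. In the third case $b_k\ge a_k\to+\infty$, so all the weights of $W$ tend to $+\infty$ and $W(z_k)\to0$. This is impossible near $x$. The first two cases give \eqref{eq:diagonal}.

Let $z=\lim z_k$. Let $\eta(t)$ be a path from $0$ in $E+\R L$ such that $z\star\exp\eta$ is defined. The element $d(a_k,b_k)$ contracts $E+\R L$. By the short path criterion, the frames $\psi_k(z_k\star\exp\eta)\,d(a_k,b_k)^{-1}$ are bounded. So, for a jet $\varphi$ of weight $(i,j)$, the sequence
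\[e^{ia_k+jb_k}\varphi(z_k\star\exp\eta)\]
is bounded. If $i\le0$, then $j\ge2$ by \eqref{eq:degree}, and the exponent tends to $+\infty$. Hence $\varphi(z\star\exp\eta)=0$.

By $Q$-invariance, the same holds for every path $c$ in $R$ such that $c\cdot o$ avoids the remaining generator of the cone. This generator has codimension $n-2\ge2$, so such paths are dense. Therefore $z$ is adapted.
\end{proof}

\subsection{The lightlike geodesics}
Fix a smooth reduction $B_0\subset B$ to a maximal compact subgroup $K\supset C$ of $P$. Call an adapted frame \emph{normal} if it has the form $z_0\exp(tZ)$ with $z_0\in B_0$.

\begin{lem}\label{lem:geodesic}
Let $z$ be adapted, with $W(z)\neq0$.
\begin{enumerate}
\item The curve $v\mapsto\pr(z\star vL)$, on its maximal interval, is an inextendible lightlike geodesic. Every jet is polynomial in $v$ along $z\star vL$.
\item The adapted frames over $\pr(z)$ form a single $Q$-orbit.
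\item The normal frames over each point of this geodesic, in the orbit $(z\star vL)Q$, form a single $C$-orbit. They lie in a compact subset of $B$ independent of $z$.
\end{enumerate}
\end{lem}

\begin{proof}
The jets are polynomial in $v$ because $\hat L$ lowers the level. Let $\gamma$ be the inextendible lightlike geodesic tangent to $L$ in the frame $z$. Lift it to a path $\hat c$ starting at $z$, and let $c$ be the corresponding path in $G$. The function $\tilde\kappa=c\cdot\kappa(\hat c)$ is continuous along $\gamma$ and independent of the lift. It vanishes when an argument is in the stabilizer algebra of $c\cdot o$.

The stabilizer algebras of two distinct points on a lightlike geodesic of the Einstein universe span a hyperplane of $\g$. So if $\tilde\kappa$ were constant near $z$, it would be zero. Hence
\[\tilde\kappa=\exp(vL)\cdot\kappa(z\star vL)\]
is a non constant polynomial in $v$. It is unbounded as $v\to\pm\infty$, so the development of $\gamma$ never reaches the point $[e_2^*]$, where $v=\infty$. This proves (1).

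Two adapted frames over $\pr(z)$ define the same direction $\ell$. The stabilizer of the direction $L$ in $P$ is $\exp(\R Z)\,Q$. Suppose that $z\exp(tZ)$ is adapted, with $t\ne0$. Then $\tilde\kappa$ is polynomial in two projective parameters with different poles. So it is constant, a contradiction. This proves (2).

We have $P=K\exp(\R Z)\,Q$, and the stabilizer of the direction $L$ in $K$ is $C$. This gives the first assertion of (3). Seen from $z_0$, the point which the development of $\gamma$ does not reach is $\exp(tZ)[e_2^*]$. It tends to $o$ as $|t|\to\infty$. By the short path criterion, $t$ is uniformly bounded.
\end{proof}

An inextendible geodesic in $M$ has infinite length in both directions. We parametrize it by its Riemannian arc length $s$. Along it we choose normal frames $z(s)=z_0(s)\exp(t(s)Z)$ with bounded derivative, depending smoothly on the initial frame. For this, take $z_0(s)$ horizontal for a fixed connection on the $C$-bundle $B_0\to B_0/C$ over the compact space of lightlike directions. Then $t'(s)$ is bounded too, since $\omega(z'(s))\in\fr$ has no $Z$-component.

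\begin{lem}\label{lem:smooth}
Let $O$ be an open set where $W\ne0$ and where collapsing points are dense. There are adapted frames over every point of $O$. Over a dense open subset of $O$ they form a smooth $Q$-subbundle of $B$, and there $\ell^\perp$ is smooth and integrable.
\end{lem}

\begin{proof}
The first assertion follows from Proposition~\ref{prop:existence}, Lemma~\ref{lem:geodesic}(3) and the closedness of the set of adapted frames. The direction $\ell$ is a semialgebraic function of $W$. By stratification, it is smooth on a dense open subset of $O$. There, the fronts are integral hypersurfaces of $\ell^\perp$.

Regard $\ell$ as a function on $B$ with values in the lightlike directions of $\g/\fp$, and fix $x\in E\setminus\{0\}$. At an adapted frame, $\hat x\ell=0$. Let $w$ be a smooth local section of $B$ with $\ell(w)=[L]$. Then $w\exp(tZ)$ is adapted for some function $t$, and
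\[\hat x\ell\,(w)+t\,\widehat{[Z,x]}\ell\,(w)=0.\]
The coefficient of $t$ is not zero, because $[Z,x]\in\g_{-1,1}$ moves the direction $L$. So $t$ is smooth.
\end{proof}

\subsection{A density on the fronts}\label{sub:density}
Let $W_1$ and $W_2$ be the parts of $W$ of weights $(1,1)$ and $(2,0)$. Consider the adapted frames over a piece of a front on which $W\neq0$. Let $f$ be the first of
\[W_1,\qquad\hat LW_2,\qquad W_2\]
which does not vanish identically there. Its weight $(i,j)$ is $(1,1)$, $(1,2)$ or $(2,0)$.

We claim that $\hat\xi f=0$ on these frames for every $\xi\in\fu+E^*$. The fields in $\fu$ annihilate all jets of level $1$. The fields of degree $1$ annihilate $W$. The derivatives of $W_2$ along $\g_{1,-1}$ are linear in $W_1$. Finally, $\hat\pi\hat LW_2=\widehat{[\pi,L]}W_2$ for $\pi\in E^*$, and $[\pi,L]\in\g_{1,-1}$. These four facts prove the claim in each of the three cases.

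So $f$ factors through the development and defines a density on $\Sph$. Let $f^z$ be the Taylor series of $x\mapsto f(z\star x)$ at $0\in E$. Jets of level $1$ are constant along $\hat L$. Hence the choice of $f$ and the claim remain valid all along the geodesics issuing from our piece of front. We obtain
\begin{equation}\label{eq:series}
f^{\,z\star vL}=f^z,\qquad f^{\,zq^{-1}}=q\cdot f^z\quad(q\in Q).
\end{equation}

\begin{defin}
An adapted frame $z$ is \emph{polynomial} if all jets of weight $(i,j)$ with $j>2ni$ vanish at $z\star\xi$, for all small $\xi\in\fs$.
\end{defin}

The set of polynomial frames is $Q_0$-invariant.

\begin{lem}\label{lem:unique}
Over a point where $W\ne0$, there is at most one $Q_0$-orbit of polynomial frames.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:geodesic}(2), two such frames have the form $z$ and $zq^{-1}$ with $q\in Q$. Choose $f$ as above for the germ of their common front. Derivatives along $E$ raise $j$, so $f$ is a non zero polynomial on $E$ in both frames. By \eqref{eq:series} and Lemma~\ref{lem:sphere}(1), the component $\pi$ of $q$ is zero.
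\end{proof}

\section{A lemma on algebraic orbits}\label{sec:orbits}

We treat two situations together.
\begin{itemize}
\item[(I)] $B'$ is the set of adapted frames, $\fn=\fu+E^*$, and $Q'=Q$.
\item[(II)] $B'$ is the set of polynomial frames, $\fn=\fu+E$, and $Q'=Q_0$.
\end{itemize}
Put $\fh=\g_{0,0}+\fn$. Through each point of $B'$ there is a local integral manifold of $\omega^{-1}(\fh)$ contained in $B'$. By a \emph{leaf} we mean an immersed integral manifold in $B'$ which is a principal $Q'$-bundle over a connected base. In (I) a leaf lies over a geodesic, and in (II) it lies over a part of a front.

Let $\cF$ be the span of the restrictions to $B'$ of the functions $\hat\xi_1\cdots\hat\xi_k\varphi$, where $k\geq0$, the $\xi_l$ are in $\fn$, and $\varphi$ is a component of $J$. These restrictions vanish for large $k$. Indeed, in (I) each derivative lowers $3i+j$, which is positive for a jet that is non zero on $B'$. In (II) each derivative lowers $2ni-j$, which is non negative for such a jet. So $\cF$ has finite dimension.

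Let $\Phi:B'\to\cF^*$ be the evaluation map. It is continuous and it determines $J$. For $\xi\in\fh$ we have $\hat\xi\Phi=A_\xi\Phi$, for some linear operator $A_\xi$. The operators $A_\xi$ with $\xi\in\fn$ are simultaneously strictly triangular, so their exponentials generate a unipotent algebraic group. This group is normalized by $CA$. Let $H$ be the product of the two groups in $\mathrm{GL}(\cF^*)$. It has finite index in a real algebraic group.

\begin{lem}\label{lem:orbits}
Let $z\in B'$ be a frame at which $J$ is an immersion, and let $\Lambda$ be a leaf through $z$.
\begin{enumerate}
\item $\Phi$ is a local diffeomorphism from $\Lambda$ to the orbit $H\Phi(z)$.
\item If $z_k\in B'$ tends to $z$ and $\Phi(z_k)\in H\Phi(z)$, then $z_k$ is in the local leaf through $z$ for large $k$.
\item If $\Lambda$ covers a half geodesic of infinite length tangent to $L$, then this half geodesic does not pass twice through a point where $W\neq0$.
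\item In situation (II), suppose that $\Lambda$ has a development sending $z$ to $1$, and let $y:\Lambda\to E\subset\Sph$ be its projection. Then $y$ takes at most $D$ values on almost every fiber of $\Phi|_\Lambda$. The integer $D$ is independent of $z$ and $\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $\Phi$ relates the fields $\hat\xi$, $\xi\in\fh$, to the linear fields $A_\xi$, which generate the Lie algebra of $H$. Brackets of the fields $\hat\xi$ are tangent to $\Lambda$. So $\Phi$ is a submersion from $\Lambda$ to the orbit. It is an immersion at $z$, so the two dimensions agree.

(2) The orbit is embedded. By (1), we have $\Phi(z_k)=\Phi(z_k')$ for some frames $z_k'\to z$ in the local leaf. Since $J$ is injective near $z$, we get $z_k=z_k'$.

(3) Suppose that it does, and let $w\in\Lambda$ lie over that point. By Lemma~\ref{lem:geodesic}(2) the geodesic is closed. By the same lemma in (I), and by Lemma~\ref{lem:unique} in (II), we have $w\star vL\in wQ'$ for infinitely many $v$. These values belong to the semialgebraic set
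\[\big\{v\in\R:\exp(vA_L)\Phi(w)\in Q'\cdot\Phi(w)\big\}.\]
Each of them is isolated in this set, by (1) and because $L\notin\fp$. But a semialgebraic set has only finitely many isolated points.

(4) Give $\Lambda$ the analytic structure pulled back by $\Phi$. The form $\omega|_\Lambda$ is the pullback of the coframe dual to the fields $A_\xi$, so it is analytic. Hence the development and the function $y$ are analytic. Near $z$ and its $C$-translates, the map $(\Phi,y)$ takes values in the image of
\[CA\times\fu\times E\ni(h,\zeta,x)\longmapsto\big(h\exp(A_\zeta)\exp(A_x)\Phi(z),\,x\big).\]
This image lies in an algebraic set of dimension at most $\dim\fs$, whose degree is bounded independently of $z$. By analyticity, all of $(\Phi,y)(\Lambda)$ lies in this set. The orbit has dimension $\dim\fs$. So, outside a subset of smaller dimension, the fibers of this algebraic set over the orbit are finite, with bounded cardinality.
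\end{proof}

\section{On the swept volume: the geodesics}\label{sec:geodesics}

This section and the next one prove the following.

\begin{prop}\label{prop:key}
Let $O$ be an open set where $W\ne0$ and where collapsing points are dense. Then $J$ is not an immersion at any frame over $O$.
\end{prop}

We argue by contradiction. After shrinking $O$, we may assume that $J$ is an immersion everywhere over $O$, and that the adapted frames over $O$ form a smooth subbundle. We may also assume that one of $W_1$, $\hat LW_2$, $W_2$ vanishes nowhere on this subbundle, while the preceding ones vanish identically. We call it $f$, and we denote its weight by $(i_0,j_0)$.

\subsection{The cross section of a beam}
Let $\Sigma\subset O$ be a small open hypersurface transverse to $\ell$, with a smooth section $z(\sigma)$ of normal frames. Let $z(\sigma,s)$ be the normal frames along the geodesic starting at $\sigma$, chosen as after Lemma~\ref{lem:geodesic}. Write
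\[z(\sigma,s)=\big(z(\sigma)\star v(s)L\big)\,q(s)^{-1},\qquad q=m\,d(a,b)\exp(\zeta)\exp(\pi).\]
Since $\omega(\partial_sz)$ is bounded, so is $q'q^{-1}$ modulo $\fu$. Thus
\begin{equation}\label{eq:lipschitz}
|a'|+|b'|+e^b|\pi'|\lesssim1.
\end{equation}

\begin{lem}\label{lem:thin}
For almost every $\sigma\in\Sigma$, we have $a(s)+(n-2)b(s)\to+\infty$ as $s\to+\infty$.
\end{lem}

\begin{proof}
We first compute the Jacobian of $(\sigma,s)\mapsto\pr\,z(\sigma,s)$. Work in the frame $z(\sigma)\star vL$. The $T$-component of a variation of $\sigma$ is independent of $v$, by \eqref{eq:variation}. For a variation tangent to the front, the $E$-component is independent of $v$, since the development in $R/U$ is constant along $\hat L$. So the determinant of $(\partial_\sigma,\partial_v)$ in this frame is constant. Passing to the normal frame multiplies it by $e^{-nb}$, and $ds\asymp e^{a-2b}dv$. The Jacobian is therefore comparable to $e^{-a-(n-2)b}$.

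Next, each $\sigma$ has a neighborhood in $\Sigma$ which its geodesic does not meet for $s>0$. Otherwise the geodesic meets $\Sigma$ at points $\sigma_k\to\sigma$. Apply Lemma~\ref{lem:orbits} in situation (I). Part (2) gives $\sigma_k=\sigma$ for large $k$, and this contradicts part (3).

So $\Sigma$ is a countable union of Borel sets $\Sigma'$ such that no geodesic starting from $\Sigma'$ returns to $\Sigma'$. Along each geodesic $W$ has finitely many zeros. Two geodesics which meet at a point where $W\ne0$ coincide, by Lemma~\ref{lem:geodesic}(2). Hence our map is injective on $\Sigma'\times(0,\infty)$, outside a null set. As $M$ has finite volume,
\[\int_0^\infty e^{-a-(n-2)b}\,ds<\infty\]
for almost every $\sigma$. The exponent is Lipschitz by \eqref{eq:lipschitz}, and the lemma follows.
\end{proof}

For the rest of this section we fix such a point $\sigma$, and write $z(s)=z(\sigma,s)$. The estimates below concern $s\to+\infty$, and their constants may depend on $\sigma$.

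\begin{lem}\label{lem:rate}
We have $b\to+\infty$, and $\pi(s)$ has a limit $\Pi$. The function
\[r=\big(|\pi-\Pi|+e^{-b}\big)^{-1}\]
has a Lipschitz logarithm, and it satisfies
\begin{equation}\label{eq:rate}
e^{b/2}\lesssim r\le e^b,\qquad 1\lesssim e^{-a}\,(re^{-b})^{n-2}.
\end{equation}
\end{lem}

\begin{proof}
The norm of $f(z(s))$ is $e^{i_0a+j_0b}|f(z(0))|$, and it is bounded. So $a+(j_0/i_0)b$ is bounded above. Since $0\le j_0/i_0\le2\le n-2$, Lemma~\ref{lem:thin} forces $b\to+\infty$. It follows that
\begin{equation}\label{eq:a}
1\lesssim e^{-a}\lesssim e^{(n-2)b}.
\end{equation}

Put $F=f^{z(0)}$. The coefficients of the series $f^{z(s)}=q(s)\cdot F$ are values of jets at normal frames, so each of them is bounded. For every $k$ we get
\begin{equation}\label{eq:coefficients}
|(\pi\cdot F)_k|\lesssim e^{-i_0a-kb}.
\end{equation}
By \eqref{eq:a}, this tends to zero when $k>i_0(n-2)$. By Lemma~\ref{lem:sphere}(3), $\pi(s)$ is bounded. For every limit point $\Pi$, the series $\Pi\cdot F$ is a polynomial. By Lemma~\ref{lem:sphere}(1), there is only one limit point.

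Apply Lemma~\ref{lem:sphere}(2) to the polynomial $\Pi\cdot F$, with $k=2i_0(n-2)$. Together with \eqref{eq:coefficients}, it gives $(e^b|\pi-\Pi|)^{2(n-2)}\lesssim e^{-a}$. By \eqref{eq:a},
\[(e^b/r)^{2(n-2)}\lesssim e^{-a}\lesssim e^{(n-2)b}.\]
Since $e^b/r\ge1$, this implies \eqref{eq:rate}. Finally, \eqref{eq:lipschitz} gives $|(1/r)'|\lesssim e^{-b}\le1/r$ almost everywhere.
\end{proof}

\subsection{A widening part of the front}
We now take $z^\sigma=z(\sigma)\exp(-\Pi)$ as base frame. This replaces $\pi$ by $\pi-\Pi$, and leaves $a$, $b$ and $m$ unchanged. So we may assume that $\Pi=0$.

For a small fixed $\varepsilon>0$, consider the frames $z(s)\star x$, where $s>-1$, $x\in E$ and $|x|<\varepsilon$. They are adapted and bounded, and the family is tangent to $\omega^{-1}(\fr)$. Its projection to $M$ is an immersion, with uniform bounds. Its development is $q(s)^{-1}\exp x$, whose projection to $\Sph$ is
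\[y(s,x)=\exp(-\pi)\big(e^bm^{-1}x\big).\]
The level curves of $y$ project to the lightlike geodesics of the front. Fix $\varepsilon'>0$ much smaller than $\varepsilon$, and put
\[\varrho(s)=\varepsilon'\inf_{s'\ge s}r(s'),\qquad\cT_\sigma=\big\{(s,x):|y(s,x)|<\varrho(s)\big\}.\]
If $|y|<\varrho(s)$, then $|\pi||y|\le\varepsilon'$. So $y=y(s,x)$ for a unique $x$, and
\begin{equation}\label{eq:section}
\tfrac12e^{-b}|y|\le|x|\le2e^{-b}|y|<\varepsilon.
\end{equation}
The function $\varrho$ is non decreasing. Therefore $\cT_\sigma$ is connected, and it is a union of half geodesics of infinite length. Let $\Lambda_\sigma$ be the $Q_0$-bundle of frames over $\cT_\sigma$ which develop into $S/U$. It contains $z^\sigma$.

\begin{lem}\label{lem:polynomial}
The frames of $\Lambda_\sigma$ are polynomial.
\end{lem}

\begin{proof}
Let $\varphi$ be a jet of weight $(i,j)$, with $j>2ni$. We prove that $\varphi=0$ on $\Lambda_\sigma$ by induction on $i$. For $i\le0$ this holds because the frames are adapted.

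Let $i\ge1$. The derivatives of $\varphi$ along $\fu$ are sums of jets of weights $(i-1,j')$ with $j'\ge j$. So they vanish on $\Lambda_\sigma$. Let $w\in\Lambda_\sigma$ have development $\exp y$. By $CA$-equivariance it is enough to consider such frames. Then $\varphi(w)=\varphi(w_s)$ for all large $s$, where $w_s$ is any frame with the same development over the point $(s,x)$ of the same half geodesic.

We compare $w_s$ with the bounded frame $z(s)\star x$. Put $\tilde b=\log r$ and $t=b-\tilde b\ge0$. Modulo $U$,
\[q(s)\exp y=m\,d(0,t)\,\exp(r\pi)\exp(y/r)\,d(a,\tilde b).\]
Here $|r\pi|\le1$ and $y/r\to0$. So $\exp(r\pi)\exp(y/r)=\exp(x')\beta$, with $x'\in E$ and $\beta$ bounded in $CA\exp E^*$. The element $\exp(-x)\,q(s)\exp y$ lies in $Q$ modulo $U$, so its factors in $\exp E$ cancel. We may therefore take
\[w_s=(z(s)\star x)\,m\,d(0,t)\,\beta\,d(a,\tilde b).\]

The last factor multiplies $\varphi$ by $e^{-ia}r^{-j}$. The factor $\beta$ replaces $\varphi$ by a bounded combination of finitely many jets of weights $(i,j')$. By \eqref{eq:degree} we have $j'\ge-i$, so the factor $d(0,t)$ multiplies these jets by at most $e^{it}\le e^{ib}$. Using \eqref{eq:rate} and \eqref{eq:a}, we find
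\[|\varphi(w)|=|\varphi(w_s)|\lesssim e^{-ia}r^{-j}e^{ib}\lesssim e^{(i(n-1)-j/2)\,b}\longrightarrow0.\qedhere\]
\end{proof}

\section{On the swept volume: the fronts}\label{sec:fronts}

By Fubini's theorem, there is a short curve $u\mapsto\sigma(u)$ in $\Sigma$, transverse to the fronts, such that Lemma~\ref{lem:thin} holds at $\sigma(u)$ for almost every $u$. We write $z^u$, $\cT_u$, $\Lambda_u$ for the corresponding objects, and consider the smooth map
\[\Psi(u,s,x)=\pr\big(z(\sigma(u),s)\star x\big).\]
In this section $\Phi$ and $H$ refer to situation (II). By Lemma~\ref{lem:polynomial}, $\Lambda_u$ is a leaf through $z^u$.

\begin{lem}\label{lem:multiplicity}
There is a Borel set $I$ of positive measure such that $\Psi$ is at most $D$-to-one on $\bigcup_{u\in I}\{u\}\times\cT_u$, after removing a null set.
\end{lem}

\begin{proof}
The frame $z^u$ is a Borel function of $u$. By Lusin's theorem, it is continuous on a compact set of positive measure. Call two points $u,u'$ of this set equivalent if $\Phi(z^u)$ and $\Phi(z^{u'})$ are in the same $H$-orbit. This relation is $\sigma$-compact. The local front through $\sigma(u)$ meets our curve only at $\sigma(u)$. So, by Lemma~\ref{lem:orbits}(2), each $u$ is isolated in its class. The compact set is thus a countable union of Borel sets containing no two distinct equivalent points. Let $I$ be one of them of positive measure.

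Fix $u\in I$. The tensor $W$ is a linear function of $\Phi$, and it is not zero at $z^u$. By Lemma~\ref{lem:orbits}(1) and analyticity, it is non zero almost everywhere on $\cT_u$. We remove the points where it vanishes. By Lemma~\ref{lem:unique}, two remaining points with the same image carry the same polynomial frames. So they have the same parameter $u$, by the choice of $I$.

After removing a further null set, Lemma~\ref{lem:orbits}(4) shows that $y$ takes at most $D$ values on the points of $\cT_u$ with a given image. By Lemma~\ref{lem:orbits}(3), each value of $y$ accounts for at most one such point.
\end{proof}

\begin{lem}\label{lem:infinite}
For every $u\in I$, we have $\int_{\cT_u}\Jac_\Psi\,ds\,dx=\infty$.
\end{lem}

\begin{proof}
Work in the bounded frame $z(\sigma(u),s)\star x$. The vectors $\partial_s$ and $\partial_x$ span $E+\R L$ modulo $\fp$, with determinant comparable to $1$. So the Jacobian is comparable to $|\tau(x)|$, where $\tau(x)$ is the $T$-component of $\omega(\partial_u)$.

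By \eqref{eq:variation}, the class of $\omega(\partial_u)$ modulo $\fr$ is obtained from its value at $x=0$ by applying $\Ad(\exp(-x))$. Hence $\tau$ is a polynomial of degree at most $2$ in $x$. As in the proof of Lemma~\ref{lem:thin}, we have $|\tau(0)|\asymp e^{-a}$. All norms on the space of such polynomials are equivalent. So the mean of $|\tau|$ over any ball centered at $0$ is at least a fixed multiple of $|\tau(0)|$.

By \eqref{eq:section}, the section of $\cT_u$ at $s$ contains the ball of radius $\varrho e^{-b}/2$. Therefore
\[\int_0^\infty e^{-a}\,(\varrho e^{-b})^{n-2}\,ds\lesssim\int_{\cT_u}\Jac_\Psi\,ds\,dx.\]
Since $r\to\infty$, there are arbitrarily large $s$ with $r(s)=\inf_{s'\ge s}r(s')$. Since $\log r$ is Lipschitz, we have $\varrho\asymp r$ on the unit interval following each such $s$. On these intervals the integrand on the left is bounded below, by \eqref{eq:rate}. So the integral diverges.
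\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
By Lemma~\ref{lem:multiplicity} and the area formula,
\[\int_I\int_{\cT_u}\Jac_\Psi\,ds\,dx\,du\le D\cdot\mathrm{vol}(M)<\infty.\]
This contradicts Lemma~\ref{lem:infinite}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:structure} and of Corollary~\ref{cor:finite}}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
It suffices to find an open set of one of the three kinds inside any non empty open set $O\subset M^{\mathrm{reg}}$. If $W=0$ on $O$, we are in case (a). Otherwise we shrink $O$ so that $W\neq0$ on it.

Suppose that collapsing points are not dense in $O$. We shrink $O$ so that it contains none. Then $\rho>0$ on $O$. By Proposition~\ref{prop:recurrence}, at each frame over $O$ the kernel of $dJ$ contains a vertical vector which generates an unbounded subgroup of $P$. Theorem~\ref{thm:frobenius} integrates it to a local conformal field vanishing at the base point. As $P$ is the group of conformal $2$-jets, we are in case (b).

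Suppose now that collapsing points are dense in $O$. By Lemma~\ref{lem:smooth}, $W$ is of type III or N, and we may shrink $O$ so that $\ell^\perp$ is smooth and integrable. By Proposition~\ref{prop:key}, the kernel of $dJ$ is not zero. Theorem~\ref{thm:frobenius} gives a non zero conformal field on a smaller open set, and we are in case (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each of the three cases of Theorem~\ref{thm:structure} provides non zero local conformal fields.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
If $J$ is an immersion over one point, it is an immersion over a neighborhood, and there are no non zero germs of conformal fields there. So it is enough to treat the second hypothesis. By Theorem~\ref{thm:main}, the Lie group $\Conf(M,\mathbf g)$ is compact. Every global conformal field vanishes on a non empty open set, hence everywhere. So the group is also discrete, and it is finite.
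\end{proof}

\end{document}
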